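\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\Si}{\Sigma}
\newcommand{\pr}{\partial}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Almost stable embedded surfaces]{A Bernstein theorem for almost stable embedded minimal and capillary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete, two-sided, embedded minimal surface in $\R^3$ which is $\delta$-stable for some $\delta>0$ is a plane, as conjectured by Meeks, P\'erez and Ros. The corresponding statement holds for capillary minimal surfaces in a half-space, at every contact angle. Both results follow from a curvature estimate that requires no bound on area or topology.
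\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Many geometric arguments produce surfaces that are stable only up to a constant. Given $\delta>0$, a two-sided minimal surface $\Si$ in $\R^3$ with second fundamental form $A$ is called \emph{$\delta$-stable} if
\begin{equation}\label{eq:delta}
\delta\int_\Si |A|^2f^2\le \int_\Si|\nabla f|^2
\end{equation}
for every compactly supported Lipschitz function $f$. For $\delta=1$ this is stability for area, and the only complete examples are planes \cite{dCP,FCS,Pog}. For small $\delta$ there are complete nonflat immersed examples, such as the universal cover of Scherk's doubly periodic surface.\footnote{Its Gauss map is the universal covering of a sphere with four punctures. The hyperbolic metric of the punctured sphere dominates a multiple of the round metric, and the hyperbolic plane has a spectral gap.} Meeks, P\'erez and Ros conjectured that there is no embedded example, however small $\delta$ is \cite{MPR06,MPR08}.

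In this paper we prove their conjecture:

\begin{theorem}\label{thm:main}
Let $\Si\subset\R^3$ be a complete, connected, two-sided, embedded minimal surface. If $\Si$ is $\delta$-stable for some $\delta>0$, then $\Si$ is a plane.
\end{theorem}

Here embedded means injectively immersed. Nothing is assumed about properness, curvature, genus or area growth.

Our method applies to capillary surfaces as well. Let $\Si$ be a minimal surface in $\R^3_+=\{x_1\ge0\}$ whose boundary meets the wall $\pr\R^3_+$ at a constant angle $\theta$. Write $k$ for the geodesic curvature of $\pr\Si$ in $\Si$. We call $\Si$ $\delta$-stable if
\begin{equation}\label{eq:deltacap}
\delta\Big(\int_\Si |A|^2f^2-\int_{\pr\Si}kf^2\Big)\le \int_\Si|\nabla f|^2
\end{equation}
for all compactly supported Lipschitz $f$, which need not vanish on $\pr\Si$. For $\delta=1$ this is stability for the capillary energy.

\begin{theorem}\label{thm:cap}
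Let $\theta\in(0,\pi)$ and $\delta>0$. A complete, connected, two-sided, embedded, $\delta$-stable capillary minimal surface in $\R^3_+$ with contact angle $\theta$ and nonempty boundary is a half-plane.
\end{theorem}

Li, Zhou and Zhu \cite{LZZ} observed that multiplying test functions by $\varphi=1-\cos\theta\,\langle\nu,e_1\rangle$, where $\nu$ is the unit normal, removes the boundary term from the stability inequality. What remains is the \emph{almost stability inequality}
\begin{equation}\label{eq:AS}
\int_\Si |A|^2f^2\le \Lambda\int_\Si|\nabla f|^2,
\end{equation}
with a constant $\Lambda$ that may be very large. They deduced flatness from \eqref{eq:AS} under the hypothesis of quadratic area growth. We show that for embedded surfaces, \eqref{eq:AS} suffices by itself.

\begin{theorem}\label{thm:curv}
Let $\Si$ be a two-sided embedded minimal surface, either without boundary in $\R^3$ or capillary with angle $\theta$ in $\R^3_+$. Suppose that \eqref{eq:AS} holds for all compactly supported Lipschitz $f$. If the closed intrinsic ball of radius $\rho$ about $x\in\Si$ is compact, then
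\[
|A|(x)\le \frac{C(\Lambda,\theta)}{\rho}.
\]
\end{theorem}

We record two consequences.

\begin{corollary}\label{cor}
Let $\delta>0$.
\begin{enumerate}
\item A complete, two-sided, embedded, $\delta$-stable minimal surface in a complete flat $3$-manifold is totally geodesic.
\item Let $\Si\subset\R^3$ be a complete, connected, two-sided, embedded minimal surface. If $\Delta+\delta|A|^2$ has finite index on $\Si$, then $\Si$ has finite total curvature.
\end{enumerate}
\end{corollary}

Historically, the study of \eqref{eq:delta} has proceeded through the operator $\Delta-2\delta K$ on an abstract surface with Gauss curvature $K$. Kawai \cite{Kaw} proved flatness of complete immersed examples for $\delta>\frac18$. Castillon \cite{Cas} and B\'erard--Castillon \cite{BC} determined what positivity of this operator implies for the intrinsic geometry. Below the threshold $\frac18$, their results require an area growth exponent that tends to $2$ as $\delta\to0$. Embedded minimal surfaces of bounded curvature have at most cubic area growth \cite{MR}, but this does not close the gap: a metric equal to $dr^2+r^4d\vartheta^2$ near infinity has cubic growth and satisfies the intrinsic inequality for small $\delta$. The closest earlier result is that of Meeks--P\'erez--Ros \cite{MPR06}, who proved Theorem \ref{thm:main} for surfaces of finite genus. To our knowledge the general case has remained open. See \cite{CM02} for the role of $\delta$-stability in curvature estimates, and \cite{HLW} for higher dimensions.

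For capillary surfaces, the case $\delta=1$ of Theorem \ref{thm:cap} is due to Li--Zhou--Zhu \cite{LZZ}, under quadratic area growth, and to Hong--Saturnino \cite{HS}. Neither needs embeddedness. Stable capillary hypersurfaces of higher dimension are treated in the recent works \cite{WZ,LLX}.

\subsection{Overview of the proof}

By a blow-up argument we may assume that $\Si$ is complete and nonflat with bounded curvature. The goal is to prove quadratic area growth. The guiding principle is that a surface with many sheets in a ball is \emph{stable on average}, whereas Pogorelov's argument \cite{Pog} shows that a stable surface cannot have many sheets.

That two disjoint nearby sheets are almost stable is a familiar fact from the work of Colding--Minicozzi \cite{CM04} and Meeks--Rosenberg \cite{MR}. We need a version which is summed over all sheets, and which tolerates regions of large curvature. To obtain it we use two weights. The weight $\varphi$ of \cite{LZZ}, which goes back to Ainouz--Souam \cite{AS}, turns the capillary boundary condition into a Neumann condition. The second weight is the gap $u$ to the next sheet in the direction $Z=\nu-\cos\theta\,e_1$. It is a supersolution of the Neumann problem up to an error $Cu^2$. The resulting loss in the stability inequality is $C\int u$. This is bounded by an ambient volume, so it does not depend on the number of sheets.

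The gap is useful only where both sheets have small curvature. To discard the rest of the surface we use the Schoen--Simon--Yau technique \cite{SSY}, which is applied to \eqref{eq:AS} in \cite[Appendix C]{LZZ}. For any $\Lambda$ it gives an $L^{2+\beta}$ bound on $|A|$ with a small $\beta>0$. Consequently the region where $|A|\ge 1/(\epsilon R)$ costs only a fraction $C\epsilon^\beta$ of the area ratio $\Theta$ at scale $R$. We arrive at
\[
\Theta(R)\le C\epsilon^{-3}+C\epsilon^\beta\,\Theta(4LR),
\]
with $C$ and $L$ independent of $\epsilon$. The same argument at unit scale shows that $\Theta$ grows polynomially, and iteration then bounds $\Theta$.

\subsection*{Outline of the paper}

Section \ref{S:prelim} contains the properties of $\varphi$ and the integral estimates. Section \ref{S:sheets} describes nearby sheets. In Section \ref{S:defect} we introduce the stability defect, bound the area by it, and estimate it. The main theorems are proved in Section \ref{S:proofs}. Appendix \ref{S:app} contains a Gauss--Bonnet inequality.

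\section{Preliminaries}\label{S:prelim}

We treat surfaces with and without boundary together.

\begin{definition}
Let $\theta\in(0,\pi)$. A \emph{$\theta$-capillary minimal surface} is a connected surface $\Si$ with a smooth minimal immersion $X:\Si\to\R^3$ and a unit normal $\nu$, such that either $\pr\Si=\emptyset$, or
\[
X(\Si)\subset\R^3_+,\qquad X(\pr\Si)\subset\pr\R^3_+,\qquad \langle\nu,e_1\rangle=\cos\theta\ \text{ on }\pr\Si.
\]
Given $\sigma\in(0,1]$, we call $\Si$ \emph{$\sigma$-embedded} if $|\nu(x)-\nu(y)|\ge\sigma$ whenever $x\ne y$ and $X(x)=X(y)$.
\end{definition}

Embedded surfaces are $1$-embedded. We prove Theorem \ref{thm:curv} for all $\sigma$-embedded surfaces, with $C$ depending also on $\sigma$. When $\pr\Si=\emptyset$ the reader may set $\theta=\frac\pi2$, so that $\varphi=1$ and $Z=\nu$ below.

\subsubsection*{Basic notations}
\begin{itemize}
\item $g$ is the induced metric, $d$ its distance, and $K=-\frac12|A|^2$ its curvature. The area of $S\subset\Si$ is $|S|$.
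\item $B_r(x)$ is an open intrinsic ball. For $Y\subset\Si$ we put $d_Y=d(\cdot,Y)$ and $N_r(Y)=\{d_Y<r\}$. A set is \emph{$r$-separated} if its points are at mutual distance at least $r$.
\item $\eta$ is the outward conormal of $\pr\Si$. The sign of $k$ is such that $k>0$ for a Euclidean disc.
\item Test functions are Lipschitz with compact support, and need not vanish on $\pr\Si$.
\item Positive constants $c,C$ depend only on $\theta,\sigma,\Lambda$.
\end{itemize}
The second variation of the capillary energy is
\[
\Q(f)=\int_\Si\big(|\nabla f|^2-|A|^2f^2\big)+\int_{\pr\Si}kf^2 .
\]

\subsection{The capillary weight}

Set
\[
w=\langle\nu,e_1\rangle,\qquad Z=\nu-\cos\theta\,e_1,\qquad \varphi=\langle Z,\nu\rangle=1-w\cos\theta .
\]
Then $1-|\cos\theta|\le\varphi\le1+|\cos\theta|$ and $|\nabla\log\varphi|\le C|A|$. The field $Z$ is transverse to $\Si$, and along $\pr\Si$ it is tangent to the wall; it is used in this way in \cite{JWXZ}. Let $\hat\Si$ be the double of $\Si$ across $\pr\Si$, with $\hat\Si=\Si$ if $\pr\Si=\emptyset$.

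\begin{lemma}\label{lem:weight}
The metric $\hat g=\varphi^2g$ extends by reflection to a smooth metric on $\hat\Si$, which is locally the induced metric of a minimal surface in $\R^3$. Its curvature is $\hat K=\sin^2\theta\,\varphi^{-4}K$. Moreover
\begin{equation}\label{eq:phi}
\Delta\varphi+|A|^2\varphi=|A|^2,\qquad
\Delta\log\varphi=\Big(1-\frac{\sin^2\theta}{\varphi^2}\Big)K,\qquad
\pr_\eta\varphi=-k\varphi .
\end{equation}
\end{lemma}

\begin{proof}
The flat case is trivial. Otherwise let $G$ be the stereographic Gauss map with pole $e_1$, and let $\omega$ be the holomorphic $1$-form with real part $dx_1$. Thus
\[
w=\frac{|G|^2-1}{|G|^2+1},\qquad g=\frac14\big(|G|+|G|^{-1}\big)^2|\omega|^2 .
\]
With $\lambda=\tan\frac\theta2$ we have $\varphi=(1+\cos\theta)(1+\lambda^2|G|^2)/(1+|G|^2)$, and hence
\[
\hat g=\frac14\big(|\lambda G|+|\lambda G|^{-1}\big)^2|\sin\theta\,\omega|^2 .
\]
This is the metric of the Weierstrass data $(\lambda G,\sin\theta\,\omega)$, a L\'opez--Ros deformation \cite{LR} of $\Si$. Along $\pr\Si$ we have $|\lambda G|=1$, and $\omega$ is imaginary. So the data extend to $\hat\Si$ by Schwarz reflection, and the extended metric is symmetric.

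The curvature forms of $g$ and $\hat g$ are minus the pullbacks of the spherical area form by $G$ and by $\lambda G$. Their ratio gives $\varphi^2\hat K=\sin^2\theta\,\varphi^{-2}K$. The second identity in \eqref{eq:phi} follows from $\varphi^2\hat K=K-\Delta\log\varphi$. The third says that $\pr\Si$ is a $\hat g$-geodesic, and the first holds because $w$ is a Jacobi field.
\end{proof}

Integrating by parts with \eqref{eq:phi} gives the identity of \cite{LZZ},
\begin{equation}\label{eq:ground}
\Q(\varphi f)=\int_\Si\big(\varphi^2|\nabla f|^2-\varphi|A|^2f^2\big).
\end{equation}
It also gives
\begin{equation}\label{eq:G}
\G(f):=\int_\Si Kf^2+\int_{\pr\Si}kf^2
=\int_\Si\Big(\frac{\sin^2\theta}{\varphi^2}Kf^2-2f\langle\nabla f,\nabla\log\varphi\rangle\Big).
\end{equation}
Note that
\begin{equation}\label{eq:QG}
\Q(f)=\int_\Si\big(|\nabla f|^2+Kf^2\big)+\G(f).
\end{equation}

\begin{lemma}\label{lem:delta}
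Inequality \eqref{eq:deltacap} implies \eqref{eq:AS} with $\Lambda=\Lambda(\delta,\theta)$.
\end{lemma}

\begin{proof}
Put $\psi=\varphi^\delta$. By \eqref{eq:phi}, $\pr_\eta\psi=-\delta k\psi$ and
\[
\Delta\psi\ge\delta\psi\,\Delta\log\varphi\ge-\tfrac\delta2|A|^2\psi .
\]
Use $\psi f$ in \eqref{eq:deltacap} and integrate by parts. The boundary terms cancel, and we obtain $\frac\delta2\int\psi^2|A|^2f^2\le\int\psi^2|\nabla f|^2$.
\end{proof}

\subsection{Local graphs}

We call $x\in\Si$ \emph{regular} if $\overline{B_1(x)}$ is compact and $|A|\le1$ on it.

\begin{lemma}\label{lem:graph}
There is $r_1=r_1(\theta)\in(0,1)$ with the following property. For each regular point $x$ there are a minimal graph $\Gamma_x$ over the disc of radius $r_1$ about $X(x)$ in the tangent plane, and a neighbourhood $U_x\subset B_{1/2}(x)$ of $x$. The map $X$ takes $U_x$ diffeomorphically onto $\Gamma_x$ if $\pr\Si=\emptyset$, and onto $\Gamma_x\cap\R^3_+$ otherwise. The graphs satisfy uniform $C^m$ bounds for every $m$.
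\end{lemma}

\begin{proof}
Without boundary this is standard. In general, the extended data $(G,\omega)$ continue $X$ across $\pr\Si$ along paths. The continuation has metric $\varphi^{-2}\hat g$ and curvature $\varphi^4\hat K/\sin^2\theta$, where $\varphi$ is computed from the continued normal and obeys the same bounds as before. So its metric and curvature are comparable at mirror points, and the standard statement applies to it. Near $\pr\Si$ it crosses the wall transversally, at an angle close to $\theta$.
\end{proof}

In particular, small balls of radius $t$ about a regular point have area comparable to $t^2$. Sequences of surfaces with bounded curvature on larger and larger balls have smooth pointed subsequential limits. The next lemma is a form of the Choi--Schoen estimate \cite{CS}.

\begin{lemma}\label{lem:conc}
If $\overline{B_\rho(y)}$ is compact and $|A|(y)\ge1/\rho$, then
\[
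\int_{B_\rho(y)}|A|^{2+\beta}\ge c\rho^{-\beta}\qquad\text{for all }\beta\in[0,1].
\]
\end{lemma}

\begin{proof}
Let $y'$ maximize $(\rho-d(y,\cdot))|A|$, and put $a=|A|(y')\ge1/\rho$. Then $B_{1/(2a)}(y')\subset B_\rho(y)$, and $|A|\le2a$ on the smaller ball. By Lemma \ref{lem:graph} and scaling, $|A|\ge a/2$ on a subset of area at least $ca^{-2}$.
\end{proof}

\subsection{Integral estimates}

\begin{lemma}\label{lem:ssy}
If \eqref{eq:AS} holds, there is $\beta=\beta(\Lambda,\theta)\in(0,1]$ such that for every test function $f\ge0$,
\[
\int_\Si|A|^{2+\beta}f^{2+\beta}\le C\int_\Si|\nabla f|^{2+\beta}.
\]
\end{lemma}

\begin{proof}
We may assume that $\Si$ is not flat. We work on $(\hat\Si,\hat g)$ with even test functions, and put $a=|\hat K|$. By Lemma \ref{lem:weight}, \eqref{eq:AS} becomes $\int af^2\le\Lambda'\int|\nabla f|^2$ for some $\Lambda'=\Lambda'(\Lambda,\theta)\ge1$. Simons' identity reads $\Delta\log a=-4a$ away from the zeros of $a$. These zeros are isolated and of finite order. Set $\gamma=1/(16\Lambda')$ and
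\[
I=\int a^{2\gamma}f^2|\nabla\log a|^2,\qquad J=\int a^{1+2\gamma}f^2,\qquad P=\int a^{2\gamma}|\nabla f|^2 .
\]
Multiply Simons' identity by $a^{2\gamma}f^2$ and integrate. The zeros of $a$ do not contribute, and we get
\[
2\gamma I\le4J+2\sqrt{IP},\qquad\text{so}\qquad \gamma I\le4J+P/\gamma .
\]
The test function $a^\gamma f\in W^{1,2}$ gives
\[
J\le2\Lambda'(\gamma^2I+P)\le\tfrac12J+4\Lambda'P .
\]
Thus $J\le8\Lambda'P$. Replace $f$ by $f^{1+2\gamma}$ and apply H\"older's inequality. This proves the lemma with $\beta=4\gamma$.
\end{proof}

The following inequality is proved in Appendix \ref{S:app}.

\begin{lemma}\label{lem:GB}
Let $\Si$ be complete, let $Y\subset\Si$ be finite, and put $f=(1-d_Y/r)_+$. Then
\[
\frac{2}{r^2}|N_r(Y)|+\G(f)\le4\pi\,\#Y .
\]
\end{lemma}

We use it in two ways. Since $K\le0$ and $\int|\nabla f|^2=|N_r(Y)|/r^2$, identity \eqref{eq:QG} gives Pogorelov's inequality
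\begin{equation}\label{eq:pog}
|N_r(Y)|\le r^2\big(4\pi\,\#Y-\Q(f)\big).
\end{equation}
Next, \eqref{eq:G} gives $-\G(f)\le C\int_{N_r(Y)}|A|^2+|N_r(Y)|/r^2$, and therefore
\begin{equation}\label{eq:tube}
|N_r(Y)|\le Cr^2\Big(\#Y+\int_{N_r(Y)}|A|^2\Big).
\end{equation}

\section{Nearby sheets}\label{S:sheets}

We compare only sheets whose \emph{oriented} normals are close. This excludes two sheets that nearly meet along the wall in the shape of a V.

\begin{lemma}\label{lem:sheets}
There are constants $0<\tau_0\ll r_0\ll r_1$ and $c_0\in(0,\sigma)$ with the following property. Let $\Si$ be $\sigma$-embedded, and let $x,y\in\Si$ be regular points with
\begin{equation}\label{eq:close}
|X(x)-X(y)|\le\tau_0,\qquad|\nu(x)-\nu(y)|\le c_0 .
\end{equation}
Then there is a smooth function $h$ on $B_{r_0}(x)$ such that $X+hZ$ parametrizes a neighbourhood of $y$ in $U_y$, taking boundary points to boundary points. For $x'\in B_{r_0}(x)$ and $|t|\le r_0$, the point $X(x')+tZ(x')$ lies above $\Gamma_y$, on the side of $\nu$, exactly when $t>h(x')$. Moreover, one of the following holds.
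\begin{enumerate}
\item $h\equiv0$ and $y\in B_{r_0}(x)$.
\item $h$ has no zeros, and interchanging $x$ and $y$ reverses its sign. Also
\begin{gather}
\|h\|_{C^3}\le C\inf|h|\le C|X(x)-X(y)|,\label{eq:harnack}\\
\big|\Div(\varphi^2\nabla h)+\varphi|A|^2h\big|\le Ch^2,\qquad |\pr_\eta h|\le Ch^2\ \text{ on }\pr\Si.\label{eq:jacobi}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $r_0$ and $c_0$ small, and then $\tau_0\ll r_0$. Near $X(x)$, the graphs $\Gamma_x$ and $\Gamma_y$ are $C^1$-close to one plane, and $Z$ is uniformly transverse to that plane. So the line in direction $Z$ through any point of $\Gamma_x$ within distance $4r_0$ of $X(x)$ crosses $\Gamma_y$ once, from below to above. The crossing parameter $h$ satisfies $|h|\le C(\tau_0+c_0r_0+r_0^2)\ll r_0$. It is small in $C^1$ and bounded in every $C^m$.

We check that boundaries correspond. Suppose one of the two sheets has a boundary point within distance $5r_0$ of $X(x)$. Then $|\nabla x_1|\ge\frac12\sin\theta$ on both graphs nearby, so $\Gamma_x$ crosses the wall within distance $Cr_0$. Since $w=\cos\theta$ along the crossing, we have $|\langle Z,e_1\rangle|\le C|x_1|$ on this part of $\Gamma_x$. The first coordinate of $X+hZ$ is therefore $x_1(1+O(h))$, which has the same sign and the same zeros as $x_1$. Thus $X+hZ$ maps $B_{4r_0}(x)$ into $X(U_y)$ and respects the boundary.

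At a zero of $h$, two points of $\Si$ have the same image, and their normals differ by at most $C(c_0+r_0)<\sigma$. The points must coincide, so $h$ vanishes nearby. Hence either $h\equiv0$ or $h$ has no zeros. In the second case $X(x)$ is below $\Gamma_y$ exactly when $X(y)$ is above $\Gamma_x$, which gives the assertion about the sign.

Both $h$ and $0$ solve the minimal surface equation with the capillary boundary condition for graphs in direction $Z$. Thus $h$ solves a homogeneous linear elliptic equation with an oblique boundary condition, with uniformly controlled coefficients. The Harnack and Schauder estimates up to the boundary \cite{Lie} give \eqref{eq:harnack}.

It remains to linearize at $h=0$. The variation $hZ$ has normal speed $\varphi h$. By \eqref{eq:phi}, the mean curvature changes, up to sign, by
\[
(\Delta+|A|^2)(\varphi h)=\varphi^{-1}\big(\Div(\varphi^2\nabla h)+\varphi|A|^2h\big).
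\]
On $\pr\Si$ the tangential parts of $e_1$ and $Z$ are $-\sin\theta\,\eta$ and $\sin\theta\cos\theta\,\eta$. So $w$ changes by
\[
\sin\theta\,\pr_\eta(\varphi h)+h\sin\theta\cos\theta\,\pr_\eta w=\sin\theta\,\varphi\,\pr_\eta h .
\]
Taylor's theorem and \eqref{eq:harnack} now give \eqref{eq:jacobi}.
\end{proof}

By \eqref{eq:harnack}, the normals at corresponding points of the two sheets differ by at most $C|h|$. We next show that sheets can collapse together only in a flat limit.

\begin{lemma}\label{lem:collapse}
Let $\Si_j$ be $\sigma$-embedded $\theta$-capillary minimal surfaces, and let $x_j,y_j\in\Si_j$. Suppose that the closed balls of radius $R_j\to\infty$ about $x_j$ and $y_j$ are compact, with $|A|$ uniformly bounded on them. Suppose also that
\[
|X(x_j)-X(y_j)|\to0,\qquad|\nu(x_j)-\nu(y_j)|\le c_0,\qquad\liminf_j d(x_j,y_j)>0 .
\]
Then every smooth pointed limit of $(\Si_j,x_j)$ is flat.
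\end{lemma}

\begin{proof}
Rescale so that $|A|\le1$. For large $j$, alternative (2) of Lemma \ref{lem:sheets} holds, and gives functions $h_j\to0$ without zeros. Applying that lemma repeatedly, we can continue $h_j$ along any path of bounded length once $j$ is large.

Let $\Si'$ be the universal cover of the limit. By monodromy and \eqref{eq:harnack}, a subsequence of $h_j/h_j(x_j)$ converges locally in $C^2$ to a function $h>0$ on $\Si'$. By \eqref{eq:jacobi},
\[
\Div(\varphi^2\nabla h)+\varphi|A|^2h=0,\qquad \pr_\eta h=0 .
\]
Multiplying by $f^2/h$ and using \eqref{eq:ground} shows that $\Q\ge0$ on $\Si'$, and that \eqref{eq:AS} holds there for some $\Lambda$. By \eqref{eq:pog}, balls of radius $r$ in $\Si'$ have area at most $4\pi r^2$. Lemma \ref{lem:ssy} then gives $A\equiv0$.
\end{proof}

\section{The stability defect}\label{S:defect}

Throughout this section, $\Si$ is a complete $\sigma$-embedded $\theta$-capillary minimal surface satisfying \eqref{eq:AS}, and $p\in\Si$ is a point with
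\begin{equation}\label{eq:norm}
|A|(p)=1,\qquad\sup_\Si|A|\le2 .
\end{equation}
Let $\bB_R$ be the open Euclidean ball of radius $R$ about $X(p)$. Let $\Si_R$ be the component of $X^{-1}(\bB_R)$ that contains $p$, and put
\[
\Theta(R)=\frac{|\Si_R|}{R^2}.
\]
We do not yet know that $\Theta(R)$ is finite.

\begin{definition}
The \emph{stability defect} $D(R)\in[0,\infty]$ is the supremum of $-\Q(f)$ over all test functions $f$ supported in $\Si_R$ with $0\le f\le1$ and $|\nabla f|\le2/R$.
\end{definition}

\subsection{The defect controls the area}

\begin{proposition}\label{prop:area}
There is $L=L(\Lambda,\theta)\ge16$ such that $\Theta(R)\le C\,D(LR)$ for all $R\ge1$.
\end{proposition}

\begin{proof}
Put $\rho=2R/r_1$. We claim that every $x\in\Si_R$ is within distance $\rho$ of a point where $|A|\ge1/\rho$. Suppose not, and apply Lemma \ref{lem:graph} at scale $\rho$. Any path from $x$ which leaves $U_x$ reaches Euclidean distance $2R$ from $X(x)$. Hence $\Si_R\subset U_x\subset B_\rho(x)$, and so $|A|(p)\le1/\rho<1$. This contradicts \eqref{eq:norm}.

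Let $S=\{d_{\Si_R}\le\rho\}\cap\{|A|\ge1/\rho\}$, and let $Y\subset S$ be finite and $2\rho$-separated. Let $r=m\rho$, with $m\ge4$ to be chosen, and put $f=(1-d_Y/r)_+$. Then $f$ is admissible in the definition of $D(2r)$, which we may assume to be finite. By \eqref{eq:pog},
\begin{equation}\label{eq:NY}
|N_r(Y)|\le r^2\big(4\pi\,\#Y+D(2r)\big).
\end{equation}
The balls $B_\rho(y)$, $y\in Y$, are disjoint, and $f\ge\frac12$ on them. Lemmas \ref{lem:conc} and \ref{lem:ssy} give
\[
c\rho^{-\beta}\,\#Y\le Cr^{-2-\beta}|N_r(Y)|\le Cm^{-\beta}\rho^{-\beta}\big(4\pi\,\#Y+D(2r)\big).
\]
Fix $m$ so large that this implies $\#Y\le D(2r)$. In particular, $S$ has a finite maximal $2\rho$-separated subset $Y$. For this $Y$, the claim gives $\Si_R\subset N_r(Y)$. Now \eqref{eq:NY} proves the proposition with $L=4m/r_1$.
\end{proof}

\subsection{Stability on average}

The next estimate is the main step. Its first term does not involve the area of $\Si$.

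\begin{proposition}\label{prop:defect}
For all $s>0$ and $R\ge20s$,
\[
D(R)\le C\Big(\frac Rs\Big)^3+Cs^\beta\int_{\Si_{2R}}|A|^{2+\beta}.
\]
If $s<\frac12$, the last term may be omitted.
\end{proposition}

\begin{proof}
The defect is scale invariant, so we rescale to $s=1$ and $R\ge20$. The surface is still nonflat with bounded curvature. Put
\[
E=\{|A|\ge1\},\qquad \Si^t=\Si_{2R}\cap X^{-1}(\bB_t),\qquad W=\Si^{R+1}\cap\{d_E>4\}.
\]
Points with $d_E>1$ are regular. If originally $s<\frac12$, then $E=\emptyset$ and $d_E=\infty$, and we set $b=0$. Otherwise we set $b=\int_{\Si_{2R}}|A|^{2+\beta}$, which we may assume to be finite. Fix $f$ as in the definition of $D(R)$. We must prove that
\begin{equation}\label{eq:goal}
\Q(f)\ge-CR^3-Cb .
\end{equation}

\medskip
\noindent\textbf{Step 1}: The gap function.
\medskip

Fix a constant $\tau>0$ which is small compared with $\tau_0$ and $c_0$. A \emph{neighbour} of $x\in W$ at \emph{height} $t\in(0,\tau)$ is a point $y\in\Si_{2R}$ such that
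\[
d_E(y)>1,\qquad X(y)=X(x)+tZ(x),\qquad|\nu(y)-\nu(x)|\le c_0 .
\]
Such a pair satisfies \eqref{eq:close}, and the function $h$ of Lemma \ref{lem:sheets} has $h(x)=t$. Conversely, we have the following.
\begin{itemize}
\item[($*$)] Let $x\in W$ and $y\in\Si_{2R}$ satisfy \eqref{eq:close}, with $d_E(y)>2$ and $h>0$. If $x'\in W\cap B_{r_0}(x)$ and $h(x')<\tau$, then the point of $U_y$ over $x'$ is a neighbour of $x'$ at height $h(x')$.
\end{itemize}
Indeed, that point lies in $B_{1/2}(y)\subset\Si_{2R}$, and its normal is within $C\tau\le c_0$ of $\nu(x')$.

Let $u(x)$ be the infimum of $\tau$ and the heights of all neighbours of $x$. A neighbour of $x$ does not lie in $B_{r_0}(x)$, and $\Si$ is not flat. So Lemma \ref{lem:collapse}, applied with $\Si_j=\Si$ and $x_j=x$, shows that $u(x)>0$.

The function $u$ may jump where the nearest neighbour runs into $E$. We call $x\in W$ \emph{exposed} if it has a neighbour $y$ with $d_E(y)\le3$, and no neighbour of smaller height has $d_E>3$. We call $y$ a \emph{witness} for $x$, and write $\E$ for the set of exposed points. If $x\in W\setminus\E$, then $u(x)$ can be computed using only neighbours with $d_E>3$.

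\medskip
\noindent\textbf{Step 2}: The discarded set is small.
\medskip

Put $T_0=\Si^{R+4}\cap\{d_E<5\}$ and $T=T_0\cup N_{r_0}(\E)$. We claim that
\begin{equation}\label{eq:T}
\int_T(1+|A|^2)\le Cb .
\end{equation}
If $E=\emptyset$, then $T=\emptyset$. Otherwise, let $Y$ be a maximal $2$-separated subset of $E\cap\Si^{R+9}$. By Lemma \ref{lem:conc} it is finite. The set $N=N_7(Y)$ satisfies $T_0\subset N\subset\Si_{2R}$, and $\#Y\le C\int_N|A|^2$. By \eqref{eq:tube} and H\"older's inequality,
\[
|N|\le C\int_N|A|^2\le C|N|^{\frac{\beta}{2+\beta}}\,b^{\frac2{2+\beta}} .
\]
Hence $|N|\le Cb$ and $\int_N|A|^2\le Cb$. This proves the bound on $T_0$.

Now let $\{x_i\}$ be a maximal $r_0$-separated subset of $\E$, with witnesses $y_i$. We show that $d(y_i,y_j)\ge\tau$ for $i\ne j$. Suppose not. Then
\[
|X(x_i)-X(x_j)|\le5\tau,\qquad |\nu(x_i)-\nu(x_j)|\le C\tau,
\]
so Lemma \ref{lem:sheets} applies to $x_i$ and $x_j$. Alternative (1) is excluded by the separation. After interchanging $i$ and $j$ if necessary, the sheet $U_{x_j}$ is the graph of a function $h>0$ over $B_{r_0}(x_i)$.

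The ball $B_\tau(y_j)$ lies on a positive graph over $B_{r_0}(x_j)$. Since it contains $y_i$, the point $X(y_i)$ lies above $\Gamma_{x_j}$. So $h(x_i)$ is smaller than the height of $y_i$. By ($*$), $x_i$ has a neighbour in $U_{x_j}$ at height $h(x_i)$, and this neighbour has $d_E>3$. That contradicts the choice of $y_i$ as a witness.

The balls $B_{\tau/2}(y_i)$ are therefore disjoint. They lie in $T_0$ and have area at least $c$, so there are at most $Cb$ of them. The set $N_{r_0}(\E)$ is covered by the balls $B_{2r_0}(x_i)$, each of which has bounded area and satisfies $|A|\le1$. This proves \eqref{eq:T}.

Let $\mathcal B=\E\cup\{d_E\le4\}$, and define
\[
\chi=\min\big\{1,(2d_{\mathcal B}/r_0-1)_+\big\},\qquad F=\chi f/\varphi,\qquad S=\spt F,
\]
with $\chi=1$ if $\mathcal B=\emptyset$. We have $\chi f=f$ outside $T$. By \eqref{eq:G} and \eqref{eq:QG}, both $\Q(f)$ and $\Q(\chi f)$ are integrals over $\Si$ with integrands bounded by $C(1+|A|^2)$. Thus
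\begin{equation}\label{eq:cut}
|\Q(f)-\Q(\varphi F)|\le Cb .
\end{equation}

\medskip
\noindent\textbf{Step 3}: The gap is almost a supersolution.
\medskip

Let $x\in S$ and $U=B_{r_0/2}(x)$. Then $U\subset W\setminus\E$. Each neighbour with $d_E>3$ of a point of $U$ determines, by Lemma \ref{lem:sheets}, a positive function $h$ on all of $U$. Let $\mathcal H$ be the family of these functions. By ($*$) and the last sentence of Step 1,
\[
u=\inf\big(\{\tau\}\cup\mathcal H\big)\quad\text{on }U .
\]
If two members of $\mathcal H$ agree at a point, they agree on $U$, because $\Si$ is $\sigma$-embedded. So $\mathcal H$ is totally ordered. If it is nonempty, then by \eqref{eq:harnack} its infimum $h$ is a $C^2$ limit of its members. Hence $h$ satisfies \eqref{eq:jacobi} and $|\nabla h|\le Ch$.

We conclude that on $U$ either $u\equiv\tau$, or $u=\min\{\tau,h\}$ with such an $h>0$. In particular $u$ is locally Lipschitz near $S$, and $|\nabla u|\le Cu$. For every test function $\zeta\ge0$ supported in $U$, we claim that
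\begin{equation}\label{eq:super}
\int_\Si\varphi^2\langle\nabla u,\nabla\zeta\rangle\ge\int_\Si\big(\varphi|A|^2u-Cu^2\big)\zeta-C\int_{\pr\Si}u^2\zeta .
\end{equation}
To see this, approximate $\min\{\tau,\cdot\}$ by smooth, concave, nondecreasing functions $\Psi$. Concavity gives
\[
\int\varphi^2\langle\nabla\Psi(h),\nabla\zeta\rangle\ge\int\varphi^2\langle\nabla h,\nabla(\Psi'(h)\zeta)\rangle .
\]
Integrate by parts, use \eqref{eq:jacobi}, and pass to the limit. This yields \eqref{eq:super} with the right side integrated over $\{u<\tau\}$. On $\{u=\tau\}$ we have $\varphi|A|^2u\le2u^2/\tau$, so the remaining part of the right side is nonpositive if $C\ge2/\tau$.

By a partition of unity, \eqref{eq:super} holds for $\zeta=F^2/u$. Since $\langle\nabla u,\nabla(F^2/u)\rangle\le|\nabla F|^2$, identity \eqref{eq:ground} gives
\[
\Q(\varphi F)\ge-C\int_\Si uF^2-C\int_{\pr\Si}uF^2 .
\]
The function $x_1$ is harmonic, with $\pr_\eta x_1=-\sin\theta$. As in \cite[Appendix C]{LZZ}, this gives the trace inequality $\sin\theta\int_{\pr\Si}uF^2\le\int_\Si|\nabla(uF^2)|$. Since $F$ and $\nabla F$ are bounded by $C$, we obtain
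\begin{equation}\label{eq:loss}
\Q(\varphi F)\ge-C\int_Su .
\end{equation}

\medskip
\noindent\textbf{Step 4}: The gaps fill a bounded volume.
\medskip

Consider the map
\[
\Phi(x,t)=X(x)+tZ(x),\qquad x\in S,\quad0<t<u(x).
\]
Its image lies in $\bB_{R+1}$, and its Jacobian is at least $c$ because $\tau$ is small. Divide the unit sphere into a fixed finite number of Borel sets of diameter at most $c_0$. We claim that $\Phi$ is injective when $\nu(x)$ is restricted to one of these sets.

Suppose that $\Phi(x,t)=\Phi(x',t')$. Then $x$ and $x'$ satisfy \eqref{eq:close}. Under alternative (1) of Lemma \ref{lem:sheets} we get $(x,t)=(x',t')$, since $X+tZ$ is injective on $B_{r_0}(x)\times(-\tau,\tau)$. Under alternative (2), we may assume that $U_{x'}$ is the graph of a function $h>0$ over $B_{r_0}(x)$. The point $\Phi(x',t')$ lies above $\Gamma_{x'}$, so $h(x)<t<u(x)$. But ($*$) gives $u(x)\le h(x)$, a contradiction.

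The area formula now gives $\int_Su\le CR^3$. Together with \eqref{eq:cut} and \eqref{eq:loss}, this proves \eqref{eq:goal}.
\end{proof}

\section{Proofs of the main theorems}\label{S:proofs}

We first rule out the surfaces of Section \ref{S:defect}.

\begin{theorem}\label{thm:bounded}
No complete $\sigma$-embedded $\theta$-capillary minimal surface satisfies both \eqref{eq:AS} and \eqref{eq:norm}.
\end{theorem}

\begin{proof}
Suppose that $\Si$ is such a surface. Combining Proposition \ref{prop:area} with the case $s=\frac14$ of Proposition \ref{prop:defect} gives
\begin{equation}\label{eq:poly}
\Theta(R)\le CR^3\qquad\text{for }R\ge1 .
\end{equation}
In particular $\Si_{R+1}$ has finite area. Small balls centred in $\Si_R$ lie in $\Si_{R+1}$ and have definite area, so $\Si_R$ is bounded in $\Si$. It is therefore relatively compact. We may then apply Lemma \ref{lem:ssy} to a radial cutoff function of $\R^3$, restricted to the component $\Si_{4R}$ and extended by zero. This gives
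\begin{equation}\label{eq:Lp}
\int_{\Si_{2R}}|A|^{2+\beta}\le CR^{-\beta}\,\Theta(4R).
\end{equation}

Let $\epsilon\in(0,\frac1{20}]$. Apply Proposition \ref{prop:defect} at radius $LR$ with $s=\epsilon LR$. By Proposition \ref{prop:area} and \eqref{eq:Lp},
\[
\Theta(R)\le C\epsilon^{-3}+C\epsilon^\beta\,\Theta(4LR)\qquad\text{for }R\ge1 .
\]
Fix $\epsilon$ so that $C\epsilon^\beta\le(4L)^{-4}$. Iterating $j$ times and using \eqref{eq:poly}, we find
\[
\Theta(R)\le2C\epsilon^{-3}+C(4L)^{-j}R^3 .
\]
Letting $j\to\infty$ shows that $\Theta$ is bounded on $[1,\infty)$. Now let $R\to\infty$ in \eqref{eq:Lp}. We get $A\equiv0$, which contradicts $|A|(p)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curv}]
Suppose that the estimate fails for a sequence of $\sigma$-embedded surfaces $\Si_j$ with the same $\Lambda$ and $\theta$. Choose points as in the proof of Lemma \ref{lem:conc}, and rescale. We obtain $p_j\in\Si_j$ and $R_j\to\infty$ such that $|A|(p_j)=1$, the ball $\overline{B_{R_j}(p_j)}$ is compact, and $|A|\le2$ on it.

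Pass to a subsequence. If $d(p_j,\pr\Si_j)$ stays bounded, translate parallel to the wall so that $X(p_j)$ stays bounded. Otherwise translate $X(p_j)$ to the origin. By Lemma \ref{lem:graph}, a further subsequence of $(\Si_j,p_j)$ converges smoothly to a complete $\theta$-capillary minimal surface $(\Si,p)$, possibly without boundary. The limit satisfies \eqref{eq:AS} and \eqref{eq:norm}.

The limit is also $c_0$-embedded. Indeed, suppose that $x\neq y$, $X(x)=X(y)$ and $|\nu(x)-\nu(y)|<c_0$. Then approximating points $x_j,y_j\in\Si_j$ satisfy the hypotheses of Lemma \ref{lem:collapse}, and so $\Si$ is flat, which it is not. This contradicts Theorem \ref{thm:bounded}, applied with $c_0$ in place of $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:cap}]
Inequality \eqref{eq:AS} holds, directly in the first case and by Lemma \ref{lem:delta} in the second. Letting $\rho\to\infty$ in Theorem \ref{thm:curv} gives $A\equiv0$. By completeness, $\Si$ is a plane or a half-plane respectively.
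\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) By \cite{FCS}, $\delta$-stability is equivalent to the existence of a positive function $v$ with $\Delta v+\delta|A|^2v\le0$. Such a function lifts to each component of the preimage of the surface in the universal cover $\R^3$. These components are complete and embedded, so Theorem \ref{thm:main} applies to them.

(2) Since the index is finite, $\Si$ is $\delta$-stable outside a compact set. Theorem \ref{thm:curv} then shows that $|A||X|$ is bounded on $\Si$. By a theorem of Meeks--P\'erez--Ros \cite{MPR16}, a complete connected embedded minimal surface in $\R^3$ with $|K||X|^2$ bounded has finite total curvature.
\end{proof}

\appendix

\section{A Gauss--Bonnet inequality}\label{S:app}

Let $M$ be a complete, connected, noncompact smooth Riemannian surface without boundary, and let $o\in M$. The inequality of Fiala and Hartman \cite{Fia,Har,ST} states that the length $\ell(t)$ of $\pr B_t(o)$ satisfies $\ell'\le2\pi-\int_{B_t(o)}K$ in the sense of distributions. Integrating twice gives
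\begin{equation}\label{eq:FH}
\frac2{r^2}|B_r(o)|+\int_MK\Big(1-\frac{d(o,\cdot)}r\Big)_+^2\le2\pi .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:GB}]
We first extend \eqref{eq:FH} to a set $Y\subset M$ of $m\ge1$ points. Remove the discs $B_\epsilon(y)$, $y\in Y$, and glue in a single sphere with $m$ holes. By rescaling a fixed model, we can give the new piece a smooth metric with diameter $O(\epsilon)$ and total absolute curvature $O(1)$. By the Gauss--Bonnet formula, its total curvature tends to $4\pi(1-m)$ as $\epsilon\to0$. The distance from a point $o$ of the new piece is $d_Y+O(\epsilon)$. Applying \eqref{eq:FH} and letting $\epsilon\to0$, we obtain
\begin{equation}\label{eq:FHm}
\frac2{r^2}|N_r(Y)|+\int_MK\Big(1-\frac{d_Y}r\Big)_+^2\le4\pi m .
\end{equation}

By the maximum principle, a complete $\theta$-capillary minimal surface is noncompact. So \eqref{eq:FHm} proves the lemma when $\pr\Si=\emptyset$.

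Suppose that $\pr\Si\ne\emptyset$. Let $\psi$ be the even extension of $-\log\varphi$ to $\hat\Si$, so that $e^{2\psi}\hat g$ is the double of $g$. The function $\psi$ is bounded and locally Lipschitz. Choose smooth functions $\psi_i\to\psi$ uniformly and in $W^{1,2}_{\mathrm{loc}}$. Apply \eqref{eq:FHm} to the complete metric $g_i=e^{2\psi_i}\hat g$ and to the union of $Y$ with its mirror image, a set of at most $2\,\#Y$ points.

Let $f_i$ be the corresponding cutoff functions. They converge uniformly to the even extension of $f$. Their supports lie in a fixed compact set and their Lipschitz constants are bounded, so their gradients converge weakly. Hence, by Lemma \ref{lem:weight} and \eqref{eq:G},
\[
\int_{\hat\Si}K_{g_i}f_i^2\,dA_{g_i}
=\int_{\hat\Si}\big(\hat Kf_i^2+\langle\nabla\psi_i,\nabla f_i^2\rangle_{\hat g}\big)\,dA_{\hat g}\longrightarrow2\G(f).
\]
The lower limit of the areas of the $r$-neighbourhoods is at least $2|N_r(Y)|$. Dividing by $2$ completes the proof.
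\end{proof}

\end{document}
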